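# Optimality of Random Guessing for Range Avoidance, and Separations of Weak Pigeonhole Principles

Claude

*Autonomous unpublished manuscript*

## Abstract

Range avoidance asks for a string outside the image of a given expanding circuit. We determine how often efficient randomised algorithms must fail at it, by carrying the nondeterministic hybrid argument of Tzameret and Zhang [TZ23] from demi-bits to interactive computation. The first two results assume subexponentially secure obfuscation and one-way functions, together with $\mathsf{coNP}\not\subseteq\mathsf{NP/poly}$.

**Random guessing is optimal:** No efficient algorithm avoids the image of circuits $C:\{0,1\}^n\to\{0,1\}^{n+1}$ with probability $1/2+1/\mathrm{poly}(n)$. This answers a question of Chung et al. [CGL+23]. More generally, for circuits $C:[a]\to[b]$, an algorithm that has $r$ attempts and is shown a preimage of each wrong one cannot push its failure probability below $(1-1/\mathrm{poly}(n))(a/b)^r$.

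**Separating pigeonhole principles:** The three usual forms of the dual weak pigeonhole principle are pairwise inequivalent over $\mathsf{PV}_1$. Earlier separations of this kind were relative to an oracle [Jer07b].

**Hardness from super-bits:** Rudich's super-bit conjecture alone forces failure probability $1/\mathrm{polylog}(n)$ at one-bit stretch, and separates the two weaker principles.

## 1 Introduction

Many objects whose existence follows from counting, such as hard truth tables and rigid matrices, are non-outputs of a small expanding circuit. A random string is often such an object. We ask whether an algorithm that reads the circuit can improve on a random string at all.

### 1.1 The randomised complexity of range avoidance

Write $[a]=\{0,\dots,a-1\}$.

**Definition 1.1** (Range avoidance [KKMP21, Kor21]). Given integers $a<b$ and a circuit $C:[a]\to[b]$, the problem $\mathsf{Avoid}$ is to find $y\in[b]\setminus\mathrm{Im}(C)$. We write $\mathsf{Avoid}[n,m]$ for the case $a=2^n$, $b=2^m$.

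Ilango, Li and Williams [ILW23] ruled out deterministic polynomial-time algorithms, assuming subexponentially secure indistinguishability obfuscation and $\mathsf{NP}\ne\mathsf{coNP}$. Later work reached nondeterministic algorithms [CL24] and replaced obfuscation by demi-bits [Ila25, RWZ26, LRZ26].

These results concern algorithms that never err. A uniform guess solves $\mathsf{Avoid}[n,n+1]$ with probability at least $1/2$. Repetition does not obviously help, since solutions are not known to be efficiently checkable.

Chung et al. [CGL+23] showed that success probability $1-n^{-c}$ is attainable if auxiliary-input one-way functions do not exist. They raised the following question, which was restated recently in [MO26].

**Open problem** ([CGL+23]). How large can the success probability of an efficient algorithm for $\mathsf{Avoid}[n,n+1]$ be? Is even $1/2+1/n$ possible?

### 1.2 Relations to bounded arithmetic

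The dual weak pigeonhole principle $\mathrm{dWPHP}^a_b$ says that $\mathsf{Avoid}$ always has a solution. It is the scheme
$$\exists y<b\ \forall x<a\ \ f(e,x)\ne y,$$
for polynomial-time $f$ with a parameter $e$. Three forms are in use. From weakest to strongest, they are
$$\mathrm{dWPHP}^{a}_{a^2}\ (a\ge2),\qquad \mathrm{dWPHP}^{a}_{2a}\ (a\ge1),\qquad \mathrm{dWPHP}^{a|c|}_{a(|c|+1)}\ (a\ge1).$$
Adding the last to Cook's theory $\mathsf{PV}_1$ gives Jeřábek's theory of approximate counting, $\mathsf{APC}_1$ [Jer07a].

Over $\mathsf S^1_2$ the three forms are equivalent. Over $\mathsf{PV}_1$, Jeřábek [Jer07b] proved independence results for such variants in the presence of an oracle. We know of no unrelativised separation between them under standard assumptions.

**Open problem** (cf. [Jer07b]). Are the three forms equivalent over $\mathsf{PV}_1$?

Both problems are governed by one game.

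**Definition 1.2** (Student–teacher game). A randomised *student* receives $C:[a]\to[b]$ and plays at most $r$ rounds. In round $i$ she guesses $y_i\in[b]$. If $y_i\notin\mathrm{Im}(C)$, she wins. Otherwise the *teacher* replies with some $x_i$ such that $C(x_i)=y_i$. The teacher is computationally unbounded but does not see her coins. She *loses* if all $r$ guesses lie in the image.

## 2 Contributions, significance and context

Our main results use the following assumption.

**Hypothesis (H).** Subexponentially secure indistinguishability obfuscation and one-way functions exist, and $\mathsf{coNP}\not\subseteq\mathsf{NP/poly}$.

The cryptographic part follows from subexponential versions of well-studied assumptions [JLS21]. The last clause holds if the polynomial hierarchy does not collapse, and also if a demi-bit exists.

### 2.1 Optimality of random guessing

Independent uniform guesses lose with probability at most $(a/b)^r$. No efficient student does noticeably better.

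**Theorem** (Informal; Theorem 4.2). Under (H), for every polynomial $r$ there is a samplable distribution on injective circuits $C:[a]\to[b]$ on which every efficient student loses with probability at least $(1-1/\mathrm{poly}(n))(a/b)^r$, infinitely often.

#### 2.1.1 Discussion and significance

The case $r=1$, $b=2a$ answers the first open problem. The error term is multiplicative, so the bound stays tight when $(a/b)^r$ is exponentially small.

Some cryptographic assumption is necessary, by the algorithm of [CGL+23]. Ordinary reductions are also of limited use, because every decision problem that reduces to $\mathsf{Avoid}$ lies in $\mathsf{AM}\cap\mathsf{coAM}$ [GLS25]. Our proof instead runs the student inside a nondeterministic circuit.

#### 2.1.2 Applications to stretch reductions

With an $\mathsf{NP}$ oracle, $\mathsf{Avoid}[n,n+1]$ reduces to $\mathsf{Avoid}[n,2n]$ [Kor21]. The oracle cannot be dropped.

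**Corollary** (Informal; Corollary 4.3). Under (H), there is no randomised polynomial-time Turing reduction from $\mathsf{Avoid}[n,n+1]$ to $\mathsf{Avoid}[n,2n]$.

#### 2.1.3 Applications in bounded arithmetic

The papers [ILW23, RWZ26] conditionally separate $\mathsf{PV}_1$ from $\mathsf{APC}_1$. We separate the principles from one another, which answers the second open problem.

**Theorem** (Informal; Theorem 4.4). Under (H),
$$\mathsf{PV}_1+\mathrm{dWPHP}^a_{a^2}\ \subsetneq\ \mathsf{PV}_1+\mathrm{dWPHP}^a_{2a}\ \subsetneq\ \mathsf{APC}_1 .$$

#### 2.1.4 Technique overview

To stretch a demi-bit, Tzameret and Zhang apply the hybrid argument to a modified distinguisher. When it attacks block $i$, it *guesses* the seeds $x_1,\dots,x_{i-1}$ of the earlier blocks. We apply this idea to the rounds of the game. An efficient reduction cannot reach round $i$, since it cannot compute the teacher's replies. Those replies are seeds, however, so a nondeterministic reduction can guess and verify them.

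The argument of [TZ23] compares a positive probability with zero. We must compare two tiny probabilities whose ratio is close to $1$, so our reduction certifies the *number* of successful guesses. For an injective circuit the replies are unique, and counting guesses is the same as counting plays.

Suppose that the student beats random guessing in round $i$. Then she names a typical non-image point slightly more often than a typical image point. From a formula $\varphi$ we produce a circuit with a marked point. The point behaves as a uniform non-image point if $\varphi$ is unsatisfiable, and as a uniform image point if $\varphi$ has a unique solution. A lower bound on the probability of naming it therefore certifies unsatisfiability. When $r=1$ there are no earlier replies, and only this last step remains.

Several ingredients come from earlier work:

- Planting an output behind a satisfying assignment is from [ILW23].
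- Round-by-round Arthur–Merlin arguments appear in [ILW23, RWZ26], for students who never lose.
- Nondeterministic hardness is used to control very small probabilities in [Dru13] and, together with obfuscation, in [IL25, NO26].
- To make the planted point look like every other image point, we use a form of the permutable pseudorandom permutations of Shmueli and Zhandry [SZ25].

### 2.2 Hardness from super-bits

Obfuscation can be avoided at the cost of a polylogarithmic factor.

**Theorem** (Informal; Theorem 5.2 and Corollary 5.3). If a super-bit exists, then every efficient constant-round student for $\mathsf{Avoid}[n,n+1]$ loses with probability at least $1/\mathrm{polylog}(n)$. Moreover, $\mathsf{PV}_1+\mathrm{dWPHP}^a_{a^2}$ does not prove $\mathrm{dWPHP}^a_{2a}$.

As in [RWZ26], we hash the output of a generator. The additional work is to bound from below the probability that a guess has a preimage.

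## 3 Preliminaries and basic concepts

### 3.1 Notations and conventions

Logarithms are to base $2$, and $[2^n]$ is identified with $\{0,1\}^n$. The transposition of $u$ and $v$ is written $(u\ v)$. For a circuit $\pi$ on $[b]$, the circuit $\pi|_a$ computes $\pi$ on $[a]$ and outputs $0$ on other inputs. Adversaries, including students, may be non-uniform.

We write $X\approx_\kappa Y$ if circuits of size $2^\kappa$ distinguish $X$ from $Y$ with advantage at most $2^{-\kappa}$.

### 3.2 Cryptographic primitives

After a polynomial rescaling of the security parameter, subexponential security takes the following form, for all large $\kappa$.

**Definition 3.1** (Indistinguishability obfuscation). An obfuscator $\mathcal O_\kappa$ maps a circuit $B$ to an equivalent circuit, in randomised time $\mathrm{poly}(\kappa,|B|)$. For equivalent circuits $B,B'$ of the same size $\mathrm{poly}(\kappa)$, it satisfies $\mathcal O_\kappa(B)\approx_\kappa\mathcal O_\kappa(B')$.

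**Lemma 3.2** (Hiding a transposition; cf. [SZ25]). Assume that subexponentially secure one-way functions exist. Given $b\ge2$ and a large $\kappa\ge\log b$, one can sample in time $\mathrm{poly}(\kappa)$ a circuit $\pi$ computing a permutation of $[b]$, with the following property. For all distinct $u,v\in[b]$ there are random circuits $\pi^0,\pi^1$ of size $\mathrm{poly}(\kappa)$, jointly distributed with $\pi$, such that:

1. $\pi^0$ computes $\pi$;
2. $\pi^1$ computes $\pi\circ(u\ v)$;
3. $\pi^0\approx_\kappa\pi^1$.

Appendix A gives a proof.

### 3.3 Nondeterministic circuits

**Lemma 3.3** (Set lower bounds [GS86]). Let $E(z,\omega)$ be a circuit of size $s$, with $\omega$ uniform on a fixed product of integer intervals. For all $\theta,\gamma\in(0,1)$ there is a nondeterministic circuit of size $\mathrm{poly}(s/\gamma)$ that accepts $z$ if $\Pr_\omega[E(z,\omega)=1]\ge\theta$, and rejects $z$ if this probability is at most $(1-\gamma)\theta$.

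This is the Goldwasser–Sipser protocol, with its error reduced and its coins fixed.

**Lemma 3.4** (Unique solutions [VV86]). Suppose that, for all large $n$, a nondeterministic circuit of size $\mathrm{poly}(n)$ does the following on circuits $\varphi$ with $n$ inputs and size at most $n^2$: it accepts the unsatisfiable ones and rejects those with exactly one satisfying assignment. Then $\mathsf{coNP}\subseteq\mathsf{NP/poly}$.

*Proof.* The Valiant–Vazirani reduction preserves unsatisfiability, and makes a satisfiable formula uniquely satisfiable with inverse-polynomial probability. Adding inputs that are forced to be $0$ ensures the size bound. By a union bound, polynomially many fixed choices of its coins include a successful one for every satisfiable formula of a given length. Accept if all the resulting circuits are accepted. ∎

**Definition 3.5** (Super-bits [Rud97]). The *nondeterministic hardness* of $G:\{0,1\}^\ell\to\{0,1\}^L$ is the least $s$ such that some nondeterministic circuit $D$ of size at most $s$ satisfies
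$$\Pr[D(U_L)=1]-\Pr[D(G(U_\ell))=1]\ge1/s.$$
A *super-bit* is a polynomial-size family with $L=\ell+1$ and hardness $2^{\ell^{\Omega(1)}}$.

Rudich showed that a super-bit yields such a family for every polynomial output length $L$.

### 3.4 Witnessing

Let $T_{\mathsf{PV}}$ be the true universal theory of the polynomial-time functions. It contains $\mathsf{PV}_1$.

**Theorem 3.6** ([KPT91]). Suppose a universal theory proves $\forall u\,\exists y\,\forall x\ \psi(u,y,x)$, with $\psi$ quantifier-free. Then there are terms $t_1,\dots,t_r$ such that it proves
$$\bigvee_{i=1}^r\psi\bigl(u,t_i(u,x_1,\dots,x_{i-1}),x_i\bigr).$$

## 4 Optimality of random guessing

Fix functions $a,b,r$ of $n$ with $2^n\le a<b\le2^{\mathrm{poly}(n)}$ and $1\le r\le\mathrm{poly}(n)$. Put $\rho=a/b$.

**Construction 4.1.** Let $\kappa=r\lceil\log b\rceil+n$. Sample $\pi$ as in Lemma 3.2 and output $C=\mathcal O_\kappa(\pi|_a)$.

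Every circuit given to $\mathcal O_\kappa$, here and below, is first padded to one common size $\mathrm{poly}(\kappa)$. This size does not depend on the student. The map $C:[a]\to[b]$ is always injective.

**Theorem 4.2** (Main theorem). Assume (H). For every polynomial-size student and every constant $c\ge1$, there are infinitely many $n$ at which the student loses the $r$-round game on Construction 4.1 with probability at least $(1-n^{-c})\rho^r$.

*Proof.* Suppose that some student violates the bound for all large $n$. We build the circuits required by Lemma 3.4.

**Choosing a round.** Let $P_i$ be the probability that her first $i$ guesses all lie in $\mathrm{Im}(C)$, with $P_0=1$. Put $\gamma=n^{-c}/r$, so that $(1-\gamma)^r\ge1-n^{-c}\ge1/2$.

By assumption, $P_r<((1-\gamma)\rho)^r$. Let $i\ge1$ be least with $P_i<((1-\gamma)\rho)^i$. Then
$$P_i<(1-\gamma)\rho P_{i-1}\qquad\text{and}\qquad P_{i-1}\ge\rho^{\,i-1}/2. \tag{1}$$
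Define
$$\theta=\frac{P_{i-1}}{a^{i-1}\,b}.$$
By (1), $\theta\ge b^{-r}/2$. Since $2^{-\kappa}\le b^{-r}2^{-n}$, for large $n$ we have
$$3\cdot2^{-\kappa}\le\gamma\theta/4. \tag{2}$$

**Guessing the earlier replies.** Consider the following polynomial-size test $T$.

> On input $(C,y)$, choose $x_1,\dots,x_{i-1}$ uniformly from $[a]$. Run the student on $C$ with these as the teacher's replies, obtaining guesses $y_1,\dots,y_i$. Accept if $C(x_j)=y_j$ for all $j<i$, and $y_i=y$.

Fix an injective $C$ and the student's coins. If the real game reaches round $i$, exactly one tuple $(x_1,\dots,x_{i-1})$ passes the checks $C(x_j)=y_j$. Otherwise no tuple does.

Now draw $C$ from Construction 4.1. Independently, draw $v$ uniformly from $[b]\setminus[a]$ and $w$ uniformly from $[a]$. Given $\pi$, the point $\pi(v)$ is uniform outside $\mathrm{Im}(C)$, and $\pi(w)$ is uniform inside it. Hence, by (1),
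$$\Pr[T(C,\pi(v))=1]=\frac{P_{i-1}-P_i}{a^{i-1}(b-a)}\ge\frac{(1-\rho)P_{i-1}}{a^{i-1}(b-a)}=\theta, \tag{3}$$
$$\Pr[T(C,\pi(w))=1]=\frac{P_i}{a^{i-1}\cdot a}\le(1-\gamma)\theta. \tag{4}$$

**Planting a formula.** Let $\varphi$ have $n$ inputs and size at most $n^2$. For $s\in[a]$ and $v\in[b]\setminus[a]$, define
$$f(x)=\begin{cases}v&\text{if }(x-s)\bmod a\text{ is below }2^n\text{ and satisfies }\varphi,\\ x&\text{otherwise.}\end{cases}$$
Sample $\pi$, choose $s$ and $v$ uniformly, and let $q(\varphi)$ be the probability that $T$ accepts the pair
$$\bigl(\mathcal O_\kappa((\pi\circ f)|_a),\ \pi(v)\bigr).$$
This experiment is carried out by a polynomial-size randomised circuit with input $\varphi$.

*Suppose that $\varphi$ is unsatisfiable.* Then $(\pi\circ f)|_a$ is equivalent to $\pi|_a$. Apply the security of $\mathcal O_\kappa$ for each fixed $\pi,s,v$, and average. By (2) and (3),
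$$q(\varphi)\ge\theta-2^{-\kappa}\ge(1-\gamma/4)\theta.$$

*Suppose that $\varphi$ has a unique solution $w_0$.* Put $w=(w_0+s)\bmod a$. This is uniform on $[a]$ and independent of $\pi$ and $v$.

Fix $s$ and $v$, and take $\pi^0,\pi^1$ from Lemma 3.2 for the transposition $(w\ v)$. On $[a]$, the function $f$ agrees with $(w\ v)$. Thus $(\pi\circ f)|_a$ is equivalent to $\pi^1|_a$, and $\pi(v)=\pi^1(w)$. It follows that
$$\begin{aligned}
\bigl(\mathcal O_\kappa((\pi\circ f)|_a),\pi(v)\bigr)
&\approx_\kappa\bigl(\mathcal O_\kappa(\pi^1|_a),\pi^1(w)\bigr)\\
&\approx\ \bigl(\mathcal O_\kappa(\pi^0|_a),\pi^0(w)\bigr)\\
&\approx_\kappa\bigl(\mathcal O_\kappa(\pi|_a),\pi(w)\bigr).
\end{aligned}$$
The first and last steps use the obfuscator. The middle step applies one polynomial-size procedure to $\pi^1\approx_\kappa\pi^0$. So each step changes the acceptance probability of $T$ by at most $2^{-\kappa}$. Averaging over $s,v$ and using (2) and (4),
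$$q(\varphi)\le(1-\gamma)\theta+3\cdot2^{-\kappa}\le(1-3\gamma/4)\theta.$$

**Certifying unsatisfiability.** We have $1-3\gamma/4\le(1-\gamma/2)(1-\gamma/4)$, and $1/\gamma$ is polynomial in $n$. Lemma 3.3 therefore gives a polynomial-size nondeterministic circuit that accepts in the first case and rejects in the second. Lemma 3.4 yields $\mathsf{coNP}\subseteq\mathsf{NP/poly}$, contradicting (H). ∎

The size of the hard circuits must grow with $r$. If $\rho\le1/2$ and $r$ exceeds their description length, a union bound gives a fixed list of $r$ guesses that wins on all of them.

### 4.1 Applications to stretch reductions

**Corollary 4.3.** Assume (H).

1. For no constant $c$ does a randomised polynomial-time algorithm solve $\mathsf{Avoid}[n,n+1]$ with probability $1/2+n^{-c}$ on all large instances.
2. No randomised polynomial-time Turing reduction from $\mathsf{Avoid}[n,n+1]$ to $\mathsf{Avoid}[m,2m]$ succeeds with probability $2/3$ for every valid oracle.

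*Proof.* Part 1 is Theorem 4.2 with $a=2^n$, $b=2^{n+1}$ and $r=1$.

For part 2, suppose that the reduction makes at most $t$ queries. Answer a query with $2^m\le tn$ by exhaustive search. Answer any other new query by a uniform string, and answer repeated queries consistently.

Each answer is invalid with probability at most $1/(tn)$. Except with probability $1/n$, the run therefore agrees with one in which invalid answers are replaced by valid ones. The resulting algorithm succeeds with probability at least $2/3-1/n$, contradicting part 1. ∎

### 4.2 Applications in bounded arithmetic

**Theorem 4.4** (Separating the pigeonhole principles). Assume (H).

1. $T_{\mathsf{PV}}+\mathrm{dWPHP}^a_{a^2}$ does not prove $\mathrm{dWPHP}^a_{2a}$.
2. $T_{\mathsf{PV}}+\mathrm{dWPHP}^a_{2a}$ does not prove $\mathrm{dWPHP}^{a|c|}_{a(|c|+1)}$.

*Proof.* In either case, suppose that the weaker scheme proves the stronger one for the circuit evaluation function. Put $\beta(d)=d^2$ in case 1 and $\beta(d)=2d$ in case 2.

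For each function $f$ whose axiom is used in the proof, introduce a Skolem symbol $g_f$. Replace the axiom by the universal statement that, for all admissible $d$,
$$g_f(e,d)<\beta(d)\ \wedge\ \bigl(x<d\to f(e,x)\ne g_f(e,d)\bigr).$$
Theorem 3.6 gives terms $t_1,\dots,t_r$ such that, under every valid interpretation of the Skolem symbols,
$$\bigvee_{i=1}^r\Bigl(t_i<b\ \wedge\ \bigl(x_i<a\to C(x_i)\ne t_i\bigr)\Bigr). \tag{5}$$
Here $C:[a]\to[b]$ is an instance of the stronger principle, and $t_i$ depends on the instance and on $x_1,\dots,x_{i-1}$. The terms contain a constant number $q$ of occurrences of Skolem symbols.

The student guesses $t_i$ in round $i$, or $0$ if $t_i\ge b$. When she needs a new value $g_f(e,d)$, she finds a valid one by exhaustive search if $d\le n$. Otherwise she chooses it uniformly from $[\beta(d)]$. She remembers her choices. This takes polynomial time, up to an exponentially small sampling error.

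Suppose that all the values chosen in a play are valid. They then extend to a valid interpretation, so (5) holds and she wins.

In case 1, each value is invalid with probability at most $1/n$, given the past. She therefore loses with probability $O(1/n)$. But Theorem 4.2 with $(a,b)=(2^n,2^{n+1})$ says that she loses with probability at least $2^{-r-1}$ infinitely often.

In case 2, each value is valid with probability at least $1/2$, given the past. She therefore wins with probability at least $2^{-q}-o(1)$. But Theorem 4.2 with $(a,b)=(n2^n,(n+1)2^n)$ says that, infinitely often, she loses with probability at least
$$\Bigl(1-\frac1n\Bigr)\Bigl(\frac n{n+1}\Bigr)^r=1-o(1).$$
Both cases are contradictory. ∎

## 5 Hardness from super-bits

In this section we do not assume (H). We first treat a single guess by an algorithm that may abstain.

**Lemma 5.1.** Suppose that a super-bit exists. There is $\varepsilon\in(0,1)$ such that the following holds for all large $\ell$ and all $1\le k\le\ell$. For some $\nu\le2\ell$ there is a distribution on circuits $C:\{0,1\}^\nu\to\{0,1\}^{\nu+k}$, samplable in size $\mathrm{poly}(\ell)$, with this property: if a randomised circuit $A$ of size at most $2^{\ell^\varepsilon}$ outputs a string rather than $\bot$ with probability $\alpha\ge2^{-\ell}$, then
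$$\Pr[A(C)\in\mathrm{Im}(C)]\ge\alpha\,2^{-k}/\ell^4.$$

*Proof.* Take $G:\{0,1\}^\ell\to\{0,1\}^{10\ell}$ of nondeterministic hardness at least $2^{\ell^{2\varepsilon}}$.

**Shortening the seed.** For some $0\le d\le\ell$, the set
$$R=\{z:2^d\le|G^{-1}(z)|<2^{d+1}\}$$
contains $G(U_\ell)$ with probability at least $1/(\ell+1)$. Hence
$$2^{\ell-d-1}/(\ell+1)\le|R|\le2^{\ell-d}.$$

A random affine map $\mathbb F_2^{\ell-d+1}\to\mathbb F_2^\ell$ has pairwise independent values. By Chebyshev's inequality, for each $z\in R$ its image misses $G^{-1}(z)$ with probability at most $1/2$. So some $\ell+1$ affine maps together meet all these fibres.

Let $G'$ select one of these maps, evaluate it, and apply $G$. It has $\nu=\ell-d+1+\lceil\log(\ell+1)\rceil$ inputs, and
$$R\subseteq\mathrm{Im}(G'),\qquad |R|\ge\frac{2^\nu}{8(\ell+1)^2}. \tag{6}$$

Put $m=\nu+k\le3\ell$. Let $C=h\circ G'$, where $h:\{0,1\}^{10\ell}\to\{0,1\}^m$ is drawn from an $\ell$-wise independent family. Define $q(z)=\Pr[A(C)=h(z)]$.

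**Most strings have large $q$.** Let $B=\{z:q(z)<\alpha2^{-m-1}\}$ and $\mu=|B|2^{-m}$. Suppose that $|B|\ge2^{2m+6}/\alpha$.

By Chebyshev's inequality and a union bound, every $y$ has at least $3\mu/4$ preimages under $h$ in $B$, except with probability $2^m\cdot16/\mu\le\alpha/4$. Thus
$$\sum_{z\in B}q(z)\ge\frac{3\alpha}4\cdot\frac{3\mu}4>\frac{\alpha\mu}2,$$
which contradicts the definition of $B$. So $|B|<2^{7\ell+6}$, and $B$ has density below $2^{-\ell}$.

**Half of $R$ has large $q$.** Lemma 3.3 gives a nondeterministic circuit $D$ of size $2^{O(\ell^\varepsilon)}$ that accepts every $z\notin B$ and rejects every $z$ with $q(z)\le\alpha2^{-m-2}$.

By the hardness of $G$, the circuit $D$ rejects $G(U_\ell)$ with probability at most $2^{-\ell}+\ell^{-3}$. Any half of $R$ has probability at least $1/(4(\ell+1))$ under $G(U_\ell)$. So $D$ accepts at least half of $R$.

Let $X=|\{z\in R:h(z)=A(C)\}|$. By (6),
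$$\mathbb E X=\sum_{z\in R}q(z)\ge\alpha|R|2^{-m-3}\ge\frac{\alpha2^{-k}}{64(\ell+1)^2}.$$

**From expectation to probability.** The probability that some $y$ has at least $\ell$ preimages under $h$ in $R$ is at most
$$2^m\binom{|R|}{\ell}2^{-m\ell}\le\frac{2^{3\ell}}{\ell!}.$$
Since $X\le2^\ell$, we get $\mathbb EX\le\ell\Pr[X\ge1]+2^{4\ell}/\ell!$. As $\alpha2^{-k}\ge2^{-2\ell}$, it follows for large $\ell$ that $\Pr[X\ge1]\ge\alpha2^{-k}/\ell^4$. Finally, $X\ge1$ implies $A(C)\in\mathrm{Im}(C)$, by (6). ∎

The teacher's replies need not be unique here, so we cannot count plays by counting replies. For constantly many rounds we can instead make the earlier replies cheap to compute.

**Theorem 5.2.** Suppose that a super-bit exists. Let $r$ be constant and $1\le k\le\log n$. There are a distribution on polynomial-size instances of $\mathsf{Avoid}[n,n+k]$ and a teacher against whom every polynomial-size student loses the $r$-round game with probability at least $2^{-kr}/(\log n)^{O(1)}$, for all large $n$.

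*Proof.* Put $e=\lceil\log r\rceil$, $\ell_0=\lceil\log n\rceil$ and $\ell_i=\lceil\ell_{i-1}^{2/\varepsilon}\rceil$. For $i=1,\dots,r$, draw $C_i$ independently from Lemma 5.1, with parameter $\ell_i$ and stretch $k+e$.

Extend each $C_i$ to $n-e$ inputs by copying the additional inputs to the output. Let $C(i,x)=C_i(x)$, where $i$ is encoded by $e$ bits and unused codes select $C_1$.

In round $i$ the teacher replies with the least preimage under $C_i$ whenever one exists. Finding it takes time $2^{2\ell_i}\mathrm{poly}(n)$. Let $P_i$ be the probability that he can reply in this way in each of the first $i$ rounds, with $P_0=1$.

Consider the following algorithm, whose input is the unextended $C_i$. It samples the other circuits and simulates $i-1$ rounds. It outputs $\bot$ if a required reply is missing, and otherwise outputs $y_i$ without its copied part.

This algorithm has size $2^{O(\ell_{i-1})}\le2^{\ell_i^\varepsilon}$. It outputs a string with probability $P_{i-1}$, which is inductively at least $n^{-O(1)}\ge2^{-\ell_i}$. Lemma 5.1 gives $P_i\ge P_{i-1}2^{-k-e}/\ell_i^4$. Each $\ell_i$ is polylogarithmic in $n$, so the bound follows. ∎

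**Corollary 5.3.** If a super-bit exists, then $T_{\mathsf{PV}}+\mathrm{dWPHP}^a_{a^2}$ does not prove $\mathrm{dWPHP}^a_{2a}$. Also, $\mathsf{Avoid}[n,n+1]$ has no deterministic polynomial-time Turing reduction to $\mathsf{Avoid}[m,2m]$.

*Proof.* Otherwise the proof of Theorem 4.4(1) or of Corollary 4.3(2) gives a constant-round student who loses with probability $O(1/n)$ against every teacher. This contradicts Theorem 5.2 with $k=1$. ∎

## 6 Conclusion and future directions

Under (H), reading the circuit gives an efficient algorithm no noticeable advantage in avoiding its image, even with a teacher's help. Several questions remain.

- Can the exact bound $1/2$ be proved without obfuscation? Do super-bits give at least a constant failure probability?
- Does a comparable bound hold for constant-depth circuits?
- Can the assumption $\mathsf{coNP}\not\subseteq\mathsf{NP/poly}$ be removed from Theorem 4.2?

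## Appendix A. Permutations that hide a transposition

We prove Lemma 3.2. Building a permutation from hypergeometric counts is due to Granboulan and Pornin [GP07], and puncturing those counts is due to Shmueli and Zhandry [SZ25]. We arrange the counts in two dimensions, so that an arbitrary transposition is handled in one step.

We use two standard tools.

- Subexponentially secure one-way functions give a *puncturable pseudorandom function* $F_K$ [HILL99, GGM86, BW13]. For any fixed polynomial-size set $Z$ of inputs, a punctured key $K\{Z\}$ evaluates $F_K$ outside $Z$. At security level $\kappa'$, we have $(K\{Z\},F_K|_Z)\approx_{\kappa'}(K\{Z\},\text{uniform})$.
- A hypergeometric distribution with $m$-bit parameters can be sampled within statistical distance $2^{-t}$ in time $\mathrm{poly}(m,t)$, with the output always in its support. One applies rejection sampling for log-concave distributions [Dev87], evaluating factorials by Stirling's series; see also [GP07].

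### A.1 Sampling a uniform permutation locally

Halve $[b]$ repeatedly to obtain a binary tree of intervals of depth $m=\lceil\log b\rceil$. Write $I_0,I_1$ for the children of $I$. A *cell* is a pair $(I,J)$ of internal nodes.

We choose numbers $N(I,J)$, meant to count the $x\in I$ with $\pi(x)\in J$. Start with $N(I,[b])=|I|$ and $N([b],J)=|J|$. Process the cells in order of increasing total depth.

At the cell $(I,J)$, the row sums $N(I_c,J)$ and column sums $N(I,J_d)$ are already defined, and each pair adds up to $N(I,J)$. Choose a nonnegative integer table $(N(I_c,J_d))_{c,d\in\{0,1\}}$ with these sums.

At the end, $N$ is additive in both arguments. Its values on pairs of leaves therefore form a permutation matrix. Every permutation arises from exactly one sequence of choices.

Suppose each table is chosen with its hypergeometric probability,
$$\frac{\prod_cN(I_c,J)!\ \prod_dN(I,J_d)!}{N(I,J)!\ \prod_{c,d}N(I_c,J_d)!}.$$
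The product over all cells telescopes in both trees to
$$\frac{\prod_xN(\{x\},[b])!\ \prod_yN([b],\{y\})!}{b!\ \prod_{x,y}N(\{x\},\{y\})!}=\frac1{b!}.$$
So the permutation is uniform.

### A.2 Proof of Lemma 3.2

Put $\kappa'=\kappa+2m+2$. Define $\pi$ by running the approximate sampler at the cell $(I,J)$ with coins $F_K(I,J)$ and error $2^{-\kappa'}/(4m^2)$.

To evaluate $\pi(x)$, descend through the intervals $J$ with $N(\{x\},J)=1$. This uses only cells $(I,J)$ with $x\in I$ and $\pi(x)\in J$, of which there are at most $m^2$. So $\pi$ has a circuit of size $\mathrm{poly}(\kappa)$.

**The two circuits.** Fix $u\ne v$. For a two-element set $Y\subseteq[b]$, let $Z_Y$ consist of the cells $(I,J)$ such that $I$ meets $\{u,v\}$ and $J$ meets $Y$.

This set has at most $4m^2$ cells, and is closed under replacing either interval by its parent. Hence the list $t$ of tables on $Z_Y$ depends only on the coins on $Z_Y$. The list $t$ determines whether the event
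$$E_Y:\quad\{\pi(u),\pi(v)\}=Y$$
holds. When it does, $t$ also determines, efficiently, the corresponding list $t'$ for $\pi\circ(u\ v)$. The map $t\mapsto t'$ is an involution on the lists satisfying $E_Y$.

Let $\Pi[Y,K\{Z_Y\},t]$ be the evaluation circuit that reads the tables on $Z_Y$ from $t$ and computes all others with the punctured key. For $Y=\{\pi(u),\pi(v)\}$, put
$$\pi^0=\Pi[Y,K\{Z_Y\},t],\qquad\pi^1=\Pi[Y,K\{Z_Y\},t'].$$
Outside $Z_Y$, the permutations $\pi$ and $\pi\circ(u\ v)$ have the same tables, and hence the same row and column sums. By induction over the cells, $\pi^0$ computes $\pi$ and $\pi^1$ computes $\pi\circ(u\ v)$.

**Indistinguishability.** For a circuit $D$ of size $2^\kappa$, write
$$\Pr[D(\pi^0)=1]-\Pr[D(\pi^1)=1]=\sum_Y\Bigl(\Pr[E_Y\wedge D(\pi^0)=1]-\Pr[E_Y\wedge D(\pi^1)=1]\Bigr).$$
For fixed $Y$, both events can be decided from $K\{Z_Y\}$ and $F_K|_{Z_Y}$ in size at most $2^{\kappa'}$. Replace $F_K|_{Z_Y}$ by uniform coins, and then replace the approximate samples on $Z_Y$ by exact ones. Each of the two probabilities changes by at most $2\cdot2^{-\kappa'}$.

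Now $t$ is independent of the punctured key. By Section A.1, it is distributed as the list of tables of a uniform permutation. That distribution is invariant under composition with $(u\ v)$, so $t$ and $t'$ are equally likely and the summand vanishes.

The original advantage is therefore at most $\binom b2\cdot4\cdot2^{-\kappa'}\le2^{-\kappa}$. ∎
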